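# The approximability of the maximum-volume submatrix problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, up to polylogarithmic factors, how well the $k$th root of the largest $k\times k$ subdeterminant of a general matrix can be approximated in polynomial time. A rectangular form of cross approximation achieves ratio $17\sqrt k$. Ratio $\sqrt k/\mathrm{polylog}\,k$ is impossible unless 3SAT can be solved in time $2^{O(n^{1/2+\delta})}$ for every $\delta>0$. Assuming only $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$, some ratio $k^{\varepsilon}$ is impossible, both for this problem and for Densest $k$-Subgraph.

## 1. Introduction

For a rational matrix $A$, let
$$\Gamma_k(A)=\max_{|I|=|J|=k}|\det A(I,J)|^{1/k}.$$
Approximating $\Gamma_k$ within a ratio $\rho$ means approximating the maximum volume within $\rho^k$.

### Previous results

Nikolov [N] obtained a constant ratio when $k$ equals one of the dimensions of $A$, and for principal minors of positive semidefinite matrices. By [CKM, Theorem 1], the latter result covers all minors of such matrices. He left general matrices open.

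Anari and Vuong [AV] gave the first guarantee for general matrices that depends only on $k$. Their analysis yields ratio $O(k^4)$. The best lower bound I know is NP-hardness for one constant ratio $c>1$ [DEFM]. This is also the lower bound in the recent paper [AFLLP], which contains a further approximation algorithm whose guarantee I have not compared with ours.

In particular, it was open whether a constant ratio, that is, a $2^{O(k)}$-approximation of the volume, is possible. Jiang and Reis [JR] point out that such an algorithm would improve the approximation of hereditary discrepancy.

### New results

Throughout, $n$ is the number of clauses of a 3SAT instance, logarithms are to base 2, and $\mathrm{SUBEXP}=\bigcap_{\delta>0}\mathrm{DTIME}(2^{n^\delta})$.

**Theorem 1.** A deterministic polynomial-time algorithm finds a $k\times k$ submatrix $B$ of $A$ with $|\det B|^{1/k}\ge \Gamma_k(A)/(17\sqrt k)$.

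**Theorem 2.** Suppose that, for some $\delta>0$, 3SAT cannot be solved in time $2^{O(n^{1/2+\delta})}$. Then no polynomial-time algorithm approximates $\Gamma_k$ within $\sqrt k/(\log k)^{3+3/\delta}$ for all large $k$.

**Theorem 3.** Suppose that $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. Then there is $\varepsilon>0$ such that no polynomial-time algorithm approximates, for all large $k$,

- (a) $\Gamma_k$ within $k^\varepsilon$, or
- (b) the maximum number of edges induced by $k$ vertices of an $N$-vertex graph (Densest $k$-Subgraph) within $k^\varepsilon$ or within $(\log N)^\varepsilon$.

The lower bounds for $\Gamma_k$ hold for matrices with entries in $\{0,\pm1\}$. Under the hypothesis of Theorem 2, the optimal approximation factor for the volume is therefore $k^{(1/2+o(1))k}$. Under the hypothesis of Theorem 3, there is no $2^{O(k)}$-approximation.

The recent refutations of the Exponential Time Hypothesis do not affect either hypothesis. Both follow from the Satisfiability Hypothesis of Stearns and Hunt, which says that 3SAT needs time $2^{n^{1-o(1)}}$; see [MIT].

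For Densest $k$-Subgraph, Khot [Kh] excluded a PTAS under the randomized version of $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$. Recent work of Czupor and of Rashkovits addresses NP-hardness of some constant ratio; see [R]. Manurangsi [M] excludes much larger ratios in terms of $N$, but under the Satisfiability Hypothesis. To my knowledge, Theorem 3(b) is the first superconstant hardness result that assumes only $\mathrm{NP}\not\subseteq\mathrm{SUBEXP}$.

### Methods and credit

Theorem 1 builds on the global analysis of cross approximation by Cortinovis, Kressner and Massei [CKM]. Instead of accumulating losses step by step, they use one factorization and control the residual through the inverse of the pivot block. We combine this with the determinant Cauchy–Schwarz inequality behind their Theorem 1. Rectangular locally maximal submatrices have been studied by Osinsky [O], among others.

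The lower bounds use different tools. Lemma 4 is a standard arithmetization, in the style of Polishchuk–Spielman and Ben-Sasson–Sudan. Lemma 5 adapts the expansion argument of Kalev and Ta-Shma [KT], which builds on Guruswami–Umans–Vadhan. The main new ingredient is Lemma 6. Its pruning and differentiation steps are inspired by the proof of the joints theorem [GK].

## 2. Proof of Theorem 1

For a list $I$ of rows and a list $J$ of $k$ columns, with repetitions allowed, put
$$v(I,J)=\det\big(A(I,J)^{\mathsf T}A(I,J)\big).$$
By Cauchy–Binet, this is the sum of the squared $k\times k$ minors of $A(I,J)$. Hence
$$\sum_{i\in I}v(I-i,J)=(|I|-k)\,v(I,J).\tag{1}$$

**Algorithm.**

1. Run $k$ steps of cross approximation with complete pivoting. If a pivot vanishes, then $\Gamma_k=0$ and we stop. Otherwise let $J$ list the pivot columns, and let $I$ list each pivot row twice.
2. While it is possible to more than double $v(I,J)$ by simultaneously replacing at most one row and at most one column, do so.
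3. Delete $k$ entries of $I$ one at a time, each time keeping $v$ as large as possible.

**Running time.** Let $u_1,\dots,u_k$ be the pivots. For each $j$, the matrix $A$ is the sum of a matrix of rank at most $j-1$ and a residual with entries bounded by $|u_j|$. So every $k\times k$ submatrix $B$ has $\sigma_j(B)\le k|u_j|$, and $\Gamma_k^k\le k^k\prod_j|u_j|$.

Step 2 therefore starts with $v\ge2^kk^{-2k}\Gamma_k^{2k}$. Since always $v\le4^k\Gamma_k^{2k}$, it makes $O(k\log k)$ moves. All the arithmetic is exact and involves numbers of polynomial bit length.

**Local optimality.** Let $(I,J)$ be the result of step 2. Put $C=A(I,J)$, $G=C^{\mathsf T}C$, $T=G^{1/2}$ and $v=\det G$. By (1), for every row $a$ and every $J'$ differing from $J$ in at most one column,
$$v(I+a,J')\le\frac{2k+1}{k+1}\cdot2v\le4v.\tag{2}$$
For a row $a$ and a column $b$, define
$$x=A(a,J)^{\mathsf T},\qquad y=G^{-1}C^{\mathsf T}A(I,b),\qquad r=A(a,b)-x^{\mathsf T}y.$$
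We claim that, for every $j$,
$$x^{\mathsf T}G^{-1}x\le3,\qquad y_j^2\le2,\qquad r^2(G^{-1})_{jj}\le20.\tag{3}$$

The first inequality follows from (2), because $v(I+a,J)=v\,(1+x^{\mathsf T}G^{-1}x)$.

For the others, multiply $A(I+a,J+b)$ on the left by the contraction $\mathrm{diag}(T^{-1}C^{\mathsf T},1)$. This does not increase the Gram determinant of any set of columns, and it gives
$$M=\begin{pmatrix}T&Ty\\x^{\mathsf T}&x^{\mathsf T}y+r\end{pmatrix}
=\begin{pmatrix}T&0\\x^{\mathsf T}&1\end{pmatrix}\begin{pmatrix}\mathrm{Id}&y\\0&r\end{pmatrix}.$$
Its first $k$ rows, with column $j$ deleted, have determinant $\pm y_j\det T$. Thus $y_j^2v\le v(I,J-j+b)\le2v$.

Now assume $r\ne0$. By the cofactor formula, $M$ with column $j$ deleted has Gram determinant
$$(\det M)^2\,\|e_j^{\mathsf T}M^{-1}\|^2\ \ge\ v\,\big\|r\,e_j^{\mathsf T}T^{-1}+y_j\,x^{\mathsf T}T^{-1}\big\|^2.$$
By (2), this is at most $4v$. Hence $|r|\,\|e_j^{\mathsf T}T^{-1}\|\le2+\sqrt6<\sqrt{20}$, which proves (3).

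**Global comparison.** Let $B$ be any $k\times k$ submatrix. Collecting the vectors $x,y$ and the residuals $r$ of its rows and columns gives $B=XY+R$. Let $\eta$ be the largest absolute entry of $R$. Reading $R/\eta$ as $0$ if $\eta=0$, we have
$$B=PQ,\qquad P=\begin{pmatrix}X&\eta\,\mathrm{Id}\end{pmatrix},\qquad Q=\begin{pmatrix}Y\\R/\eta\end{pmatrix}.$$
Cauchy–Binet and Cauchy–Schwarz give $(\det B)^2\le\det(PP^{\mathsf T})\det(Q^{\mathsf T}Q)$.

By (3) and Hadamard's inequality, $\det(Q^{\mathsf T}Q)\le(3k)^k$. By (3) and AM–GM,
$$\det(PP^{\mathsf T})=\det(X^{\mathsf T}X+\eta^2\mathrm{Id})
\le v\left(\frac{\operatorname{tr}(XG^{-1}X^{\mathsf T})+\eta^2\operatorname{tr}G^{-1}}{k}\right)^k\le23^kv.$$
Thus $\Gamma_k^{2k}\le(69k)^kv$.

By (1), step 3 returns a matrix with squared determinant at least $v/\binom{2k}{k}\ge4^{-k}v$. This is positive, so its rows are distinct, as are its columns. Since $4\cdot69<17^2$, the theorem follows. ∎

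## 3. Encoding 3SAT by labelled lines

Fix an integer $m\ge2$. Implied constants may depend on $m$. Let $\Phi$ be a formula with $n$ clauses of three literals each. Let $h$ be the least multiple of 3 with $h^m\ge3n$. For a prime $p$, set
$$d=4mh,\qquad K=2p^m,\qquad s=\lceil\log(pK)\rceil,\qquad \Delta=14m^5s^2d^2.$$
Then $\Delta=O(n^{2/m}\log^2p)$. We always choose $p>\Delta$.

### 3.1 Tests on axis-parallel lines

**Lemma 4.** There is $\kappa\le3m^2$ with the following property. For each axis-parallel line $\ell\subset\mathbb F_p^m$ there is a polynomial-time test on $\kappa$-tuples $F$ of polynomials, depending only on $F|_\ell$, such that:

- (a) If $\Phi$ is satisfiable, some $F$ of total degree at most $d$ passes on every line.
- (b) If $\Phi$ is unsatisfiable and $F$ has individual degrees at most $d$, then there are a direction $i$ and a nonzero polynomial $\Psi$, of individual degrees at most $4d$, that vanishes on every line of direction $i$ on which $F$ passes.

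*Proof.* Let $H=\{0,\dots,h-1\}$. Repeat clauses until there are $h^m$ literal occurrences. Place the occurrences on $H^m$, with each clause inside a line parallel to the first axis. Let $\pi$ be a permutation whose cycles are the sets of occurrences of the variables.

We can write $\pi=\pi_1\circ\dots\circ\pi_{2m-1}$, where each factor changes only one fixed coordinate. To see this, form a bipartite multigraph on two copies of the set of grid lines parallel to the last axis, joining the line of $u$ to the line of $\pi(u)$. It is $h$-regular, so we can find a proper edge colouring by $H$. First move each $u$ within its line to the layer given by its colour. Next move it within that layer to its target line, using induction in all layers simultaneously. Finally move it within the target line.

The formula is satisfiable exactly when there are $f_0,\dots,f_{2m-2}:H^m\to\mathbb F_p$ satisfying:

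- $f_0^2=f_0$;
- at each cell, the cubic equation in $f_0$ that expresses its clause;
- $f_j=f_{j-1}\circ\pi_j$ for $1\le j\le2m-1$, where $f_{2m-1}$ means $f_0$.

These are $2m+1$ families of equations, each associated with one direction $i$. Write a cell as $(a,y)$, where $a$ is its $i$th coordinate. The equation at that cell has the form
$$E_a\big(y;(f_j(b,y))_{j,\,b\in H}\big)=0$$
and has degree at most 3 in the values $f_j(b,y)$. Interpolate its coefficients by polynomials in $y$ of individual degrees less than $h$.

Let $Z(t)=\prod_{a\in H}(t-a)$. For each family, introduce $m-1$ further polynomials $W_l$, $l\ne i$. The tuple $F$ consists of all the $f_j$ and $W_l$, so $\kappa=2m^2+m-2$. The test on the line of direction $i$ with fixed coordinates $y\in\mathbb F_p^{m-1}$ checks, for each family of that direction,
$$E_a\big(y;(f_j(b,y))_{j,b}\big)=\sum_{l\ne i}Z(y_l)\,W_l(a,y)\qquad(a\in H).\tag{4}$$

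For (a), extend a solution $(f_j)$ to polynomials of individual degrees less than $h$. The left side of (4) vanishes on $H^{m-1}$ and has total degree at most $4(m-1)h$. Division by the $Z(y_l)$, followed by interpolation in $a$, gives $W_l$ of total degree at most $d$.

For (b), some equation (4) is not an identity in $y$, since otherwise the restriction to $H^m$ would give a satisfying assignment. Let $\Psi$ be the difference of its two sides. Its individual degrees are at most $h+3d\le 4d$. ∎

### 3.2 Labels

Let $m\le D<p$, and put $v_i=(1,i,\dots,i^{m-1})$ for $i\in[D]$. Any $m$ of these vectors form a basis of $\mathbb F_p^m$, so every $m$-set $S\subseteq[D]$ defines *$S$-coordinates*. Let $\partial_i$ be differentiation along $v_i$, and write $\partial^a=\prod_i\partial_i^{a_i}$.

Let $\mathcal P$ be the space of families $F=(F^S)_S$, where each $F^S$ is a $\kappa$-tuple of polynomials of total degree at most $d$. In the following definitions, $a$ ranges over $\{0,\dots,s\}^D$.

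- A **labelled point** is a point $x$ together with the values $(\partial^aF(x))_a$ of some $F\in\mathcal P$.
- A **labelled line of direction $i$** is a line $\ell=\{x+\tau v_i\}$ together with the univariate polynomials $(\partial^aF|_\ell)_a$ of some $F\in\mathcal P$. We require that, for each $S\ni i$, the tuple $F^S$ passes the test on $\ell$ in $S$-coordinates.

The family $F$ itself is not part of a label. A labelled point *lies on* a labelled line if it is obtained by evaluating that line's polynomials at a point of $\ell$. Each labelled line thus has exactly one labelled point over each of its $p$ points.

If $\Phi$ is satisfiable, Lemma 4(a), applied in each coordinate system, gives a single $F$ that labels all points and all lines of the $D$ directions consistently.

The operators $\partial^a$ are polynomials of degree at most $sD$ in $m$ partial derivatives, so they span a space of dimension at most $(sD+1)^m$. The labels of a given point or line therefore lie in a computable vector space of dimension at most $\kappa D^m(d+1)(sD+1)^m$. All labels and incidences can be listed in time
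$$2^{O(D^{2m}\,n^{1/m}\,(\log p)^{m+1})}.\tag{5}$$

## 4. Two incidence bounds

Let $\Lambda$ be a set of at most $K$ labelled lines. For a labelled point $\omega$, let $n_i(\omega)$ be the number of lines of $\Lambda$ of direction $i$ through $\omega$.

**Lemma 5.** $\displaystyle\sum_\omega\sum_i\max\{n_i(\omega)-1,0\}\le sd\,|\Lambda|$.

*Proof.* We mark at most $sd$ points on each labelled line as exceptional, so that distinct lines of the same direction never share a point that is nonexceptional for both. This implies the bound.

It suffices to treat the members of $\Lambda$ over one geometric line, of direction $i$. Their labels are determined by the entries with $a_i=0$. Choose a linear combination of these entries, over $\overline{\mathbb F}_p$, that sends distinct labels to distinct polynomials $g(\tau)$. If two labelled lines share a point at $\tau=\alpha$, their polynomials have the same derivatives of orders $0,\dots,s$ at $\alpha$.

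Write $Q[g]=Q(g,g',\dots,g^{(s)})$. Since $2^{s+1}>K((s+1)d+1)$, linear algebra gives a nonzero multilinear $Q_0(z_0,\dots,z_s)$ with $Q_0[g]=0$ for all our polynomials $g$. Successively write
$$Q_j=Q_{j+1}z_{r_j}+B_j,$$
where $z_{r_j}$ is the last variable occurring in $Q_j$, and $Q_{j+1},B_j$ involve only earlier variables. The sequence ends at a nonzero constant.

Let $j(g)$ be the least $j$ with $Q_{j+1}[g]\ne0$. Mark the roots of this polynomial, of which there are at most $sd$.

Suppose $g$ and $\tilde g$ have the same derivatives up to order $s$ at a point $\alpha$ that is nonexceptional for both. If $j=j(g)<j(\tilde g)$, then
$$0\ne Q_{j+1}[g](\alpha)=Q_{j+1}[\tilde g](\alpha)=0,$$
which is impossible. By symmetry, $j(g)=j(\tilde g)=j$.

Both polynomials now solve the differential equation $Q_j[\cdot]=0$, whose leading coefficient is nonzero at $\alpha$. Repeated differentiation of this equation determines all their higher derivatives at $\alpha$. Since their degrees are less than $p$, we get $g=\tilde g$. ∎

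For an $m$-set $S$, call $\omega$ an **$S$-joint** if $n_i(\omega)\ge1$ for all $i\in S$.

**Lemma 6.** If $\Phi$ is unsatisfiable, there are at most $\Delta|\Lambda|$ $S$-joints.

*Proof.* Suppose there are more. We will show that many of the labels come from a single polynomial tuple, contradicting Lemma 4(b). Rename $S$ as $[m]$ and use $S$-coordinates.

Assign to each joint one line of $\Lambda$ through it in each direction of $S$. Call a nonempty set of joints *$t$-rich* if every line assigned to one of its members is assigned to more than $t$ of them.

While some line is assigned to between 1 and $\Delta$ remaining joints, delete those joints. Each line is used at most once in this process, so a $\Delta$-rich set $\Omega$ remains. Moreover, $|\Omega|\le pK<2^{s+1}$. From now on, "line" means a line assigned to a member of the current set $\Omega$.

Introduce variables $x_1,\dots,x_m$ and $z_{c,a}$, for $c\in[\kappa]$ and $a\in\{0,\dots,s\}^m$. At a joint they evaluate to its coordinates and to its label entries for $\partial^aF^S_c$. A polynomial $P$ in these variables restricts on each line $\lambda$ to a univariate polynomial $P|_\lambda$ of degree at most $d\deg P$.

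**Step 1: a differential equation in each direction.** Process the $\kappa m$ pairs $(c,i)$ in turn. Since $|\Omega|<2^{s+1}$, some nonzero multilinear polynomial in $z_{c,0},z_{c,e_i},\dots,z_{c,re_i}$ vanishes on $\Omega$, with $r\le s$. Take $r$ minimal and write this polynomial as
$$A\,z_{c,re_i}+B,\tag{6}$$
where $A$ and $B$ involve only the earlier variables.

By minimality, $A$ is a nonzero polynomial and does not vanish on all of $\Omega$. Delete the joints at which $A=0$. Each surviving line has $A|_\lambda\ne0$, so it loses at most $sd$ joints.

Put $w=\kappa ms+1$ and $q_0=4m^2sd$. Since $\kappa\le 3m^2$, we have $\Delta\ge wq_0d+\kappa msd$. Hence the final set $\Omega$ is $wq_0d$-rich.

Let $U$ be the product of all the polynomials $A$. It vanishes nowhere on $\Omega$, and $\deg U<w$.

**Step 2: differentiating identities.** Elements of the ring $\mathcal R=\mathbb F_p[x,z,1/U]$ can be evaluated on $\Omega$, and they restrict to rational functions on lines. Write $\varphi\approx\psi$ if $\varphi$ and $\psi$ agree on $\Omega$.

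Say that $\varphi$ has *complexity at most $q$* if $\varphi=P/U^q$ with $\deg P\le wq$. Variables have complexity at most 1. Complexity is at most additive under products, and sums do not increase it. By richness,
$$\varphi\approx0\text{ and }\varphi\text{ has complexity at most }q_0\quad\Longrightarrow\quad\varphi|_\lambda=0\text{ on every line }\lambda.\tag{7}$$

Let $\mathcal R_i$ be the subring generated by $x$, $1/U$ and the $z_{c,a}$ with $a_i<s$. Let $\mathcal R_0$ be generated by $x$, $1/U$ and the $z_{c,a}$ with all $a_j<s$. Note that $U$ involves only variables of $\mathcal R_0$.

Define a formal derivation $\partial_i:\mathcal R_i\to\mathcal R$ by
$$\partial_ix_i=1,\qquad\partial_ix_j=0\quad(j\ne i),\qquad\partial_iz_{c,a}=z_{c,a+e_i}.$$
It raises complexity by at most 1. On a line of direction $i$, the definition of labels gives $(\partial_i\varphi)|_\lambda=(\varphi|_\lambda)'$. Every joint lies on such a line, so (7) yields
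$$\varphi\in\mathcal R_i,\ \ \varphi\approx0,\ \ \varphi\text{ has complexity at most }q_0\quad\Longrightarrow\quad\partial_i\varphi\approx0.\tag{8}$$

**Step 3: derivatives beyond order $s$.** Let $z_{c,a}$ be a variable of $\mathcal R_0$ with $a_i=s-1$. Take the relation (6) for $(c,i)$ and put $b=a+(1-r)e_i$. The relation $z_{c,re_i}+B/A\approx0$ has complexity at most 1. Applying (8) repeatedly gives
$$z_{c,a+e_i}\approx\partial^b(-B/A).\tag{9}$$
The right side has complexity at most $ms+1$. It belongs to $\mathcal R_0$, because its variables have order at most $(r-1)+b_i=s-1$ in direction $i$, and at most $a_j<s$ in each other direction $j$.

Define a derivation $\delta_i:\mathcal R_0\to\mathcal R_0$ as follows. On the variables with $a_i=s-1$, use the right side of (9). On all other variables, let $\delta_i$ agree with $\partial_i$. By the chain rule,
$$\delta_i\varphi\approx\partial_i\varphi\qquad(\varphi\in\mathcal R_0),$$
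and $\delta_i$ raises complexity by at most $ms+2\le2ms$. Thus (8) also holds for $\delta_i$ on $\mathcal R_0$.

If $\varphi$ has complexity at most $q_0-2ms$, then (7), applied to $\delta_i\varphi-\partial_i\varphi$, gives
$$(\delta_i\varphi)|_\lambda=(\varphi|_\lambda)'\quad\text{on lines of direction }i.\tag{10}$$

These derivations commute on $\Omega$. Indeed, let $i\ne j$, and let $z_{c,a}$ be a variable of $\mathcal R_0$. Applying (8) to $\delta_jz_{c,a}-z_{c,a+e_j}\in\mathcal R_i$ gives
$$\delta_i\delta_jz_{c,a}\approx z_{c,a+e_i+e_j},$$
which is symmetric in $i$ and $j$. The commutator is a derivation and kills every $x_l$. Hence $\delta_i\delta_j\varphi\approx\delta_j\delta_i\varphi$ for all $\varphi\in\mathcal R_0$.

Applying at most $md+1$ of the $\delta_i$ to $z_{c,0}$ gives complexity at most $1+2ms(md+1)\le q_0$. By the commutation relation and (8), the resulting values on $\Omega$ do not depend on the order of application. Finally, the labels have degree at most $d$, so (10) gives
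$$\delta_i^{d+1}z_{c,0}\approx0.\tag{11}$$

**Step 4: a global polynomial.** With new indeterminates $X=(X_1,\dots,X_m)$ and $\delta^a=\delta_1^{a_1}\cdots\delta_m^{a_m}$, define
$$T_c(X)=\sum_{a\in\{0,\dots,d\}^m}\frac{\delta^az_{c,0}}{a!}\,(X-x)^a\ \in\ \mathcal R_0[X].$$
Apply $\delta_i$ coefficientwise. On $\Omega$ the resulting sum telescopes. The remaining terms have $a_i=d$, and they vanish by reordering the derivations and using (11) and (8). Thus $\delta_i\varphi\approx0$ for every coefficient $\varphi$ of $T_c$.

Such a coefficient has complexity at most $1+2m^2sd+md\le q_0-2ms$. By (7) and (10), its restriction to any line has derivative zero, and so lies in $\mathbb F_p(\tau^p)$. Its numerator and denominator have degree at most $wq_0d<p$. The restriction is therefore constant.

Evaluate the coefficients of $(T_c)_c$ at one joint to obtain a tuple $F$ of individual degrees at most $d$. Let $\Omega'$ be the set of joints of $\Omega$ that yield this same tuple. By constancy along lines, $\Omega'$ is $wq_0d$-rich, and in particular $4d$-rich.

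Since $T_c(x)=z_{c,0}$, we have $z_{c,0}=F_c(x)$ on $\Omega'$. On every line assigned to $\Omega'$, the label for $F^S$ therefore equals the restriction of $F$. So $F$ passes the test on all these lines.

The polynomial $\Psi$ from Lemma 4(b) now vanishes on $\Omega'$. By $4d$-richness, it vanishes identically on every line assigned to $\Omega'$. Hence all its first partial derivatives vanish on $\Omega'$. Repeating the argument shows that all its higher derivatives do too. But $\Psi\ne0$ and $4d<p$, so one of its derivatives is a nonzero constant. This is a contradiction. ∎

## 5. Proof of Theorem 2

Let $\chi$ be the quadratic character of $\mathbb F_p$. We use the standard identity
$$\sum_{\xi\in\mathbb F_p}\chi(\xi-j)\chi(\xi-j')=\begin{cases}p-1,&j=j',\\-1,&j\ne j'.\end{cases}\tag{12}$$
In this section and the next, matrices and graphs that are too small for the chosen $k$ are padded with zeros or isolated vertices.

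Take $m=D=2$ and $k=p-1$, and use coordinates in the basis $v_1,v_2$. Index the rows of $A$ by the labelled lines of direction 1 and the columns by those of direction 2. If two such lines share a labelled point over $(x_1,x_2)$, their entry is $\chi(x_1-x_2)$. Otherwise it is 0.

**Satisfiable case.** A consistent labelling gives the $p\times p$ submatrix $(\chi(x_1-x_2))$. By (12), it has $p-1$ singular values equal to $\sqrt p$ and one equal to zero. The squares of its $p^2$ minors of order $k$ therefore sum to $p^k$. Hence
$$\Gamma_k(A)\ge p^{1/2-1/k}\ge\sqrt p/2.$$

**Unsatisfiable case.** Let $B$ be a $k\times k$ submatrix, and let $\Lambda$ be its set of at most $2k$ lines. The matrix $B$ is a sum, over the joints $\omega$, of constant $n_1(\omega)\times n_2(\omega)$ blocks with entries in $\{0,\pm1\}$. By Lemmas 5 and 6, its nuclear norm satisfies
$$\sum_j\sigma_j(B)\le\sum_{\text{joints }\omega}\sqrt{n_1(\omega)n_2(\omega)}
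\le\sum_{\text{joints }\omega}\frac{n_1(\omega)+n_2(\omega)}2\le2k\Delta+ksd\le3k\Delta.$$
AM–GM gives $\Gamma_k(A)\le3\Delta$.

**Parameters.** By trial division, find a prime with $n^{\delta/3}\le\log p\le n^{\delta/3}+2$. Then
$$\Delta=O(n\log^2p)=O\big((\log p)^{2+3/\delta}\big).$$
For large $n$, we have $p>\Delta$, and the gap $\sqrt p/(6\Delta)$ exceeds $\sqrt k/(\log k)^{3+3/\delta}$. By (5), a polynomial-time algorithm with that ratio would decide $\Phi$ in time $2^{O(n^{1/2+\delta})}$. ∎

## 6. Proof of Theorem 3

By hypothesis, there is $\delta>0$ such that 3SAT has no $2^{O(n^\delta)}$-time algorithm. Fix $m\ge2$ with $2/m<\delta$. Choose
$$D=\lceil n^{1/(2m^2)}\rceil,\qquad n^2\le p\le2n^2,\qquad t=\lfloor p/D\rfloor,\qquad M=p^m.$$
We have $D^{m+2}\Delta=O(n^{3/m}\log^2n)$. So, for large $n$, both $D\ge m$ and $p\ge2D^{m+2}\Delta$ hold. The time bound (5) is $2^{O(n^\delta)}$.

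Form a bipartite graph whose left vertices are the labelled points. Its right vertices are the pairs $(\lambda,j)$, where $\lambda$ is a labelled line and $j\in[t]$. Join $\omega$ to $(\lambda,j)$ when $\omega$ lies on $\lambda$.

**Satisfiable case.** A consistent labelling gives a subgraph with $M$ left vertices and $L=Dt\,p^{m-1}$ right vertices, where $M/2\le L\le M$. Each right vertex has degree $p$. This subgraph has at least $Mp/2$ edges.

**Unsatisfiable case.** Let $P$ be a set of labelled points and $\Lambda$ a set of at most $K=2M$ labelled lines. A point that is not an $S$-joint for any $S$ meets fewer than $m$ directions of $\Lambda$. By Lemma 6, there are at most $D^m\Delta|\Lambda|$ other points, each meeting at most $D$ directions. Lemma 5 accounts for repeated directions. The number of incidences is therefore at most
$$m|P|+D^{m+1}\Delta|\Lambda|+sd|\Lambda|\le m|P|+\frac pD|\Lambda|.$$
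Apply this separately for each $j\in[t]$. Every subgraph with at most $2M$ vertices on each side then has at most
$$2Mmt+\frac{2Mp}D\le\frac{3mMp}D\tag{13}$$
edges.

**Proof of (b).** Take $k=2M$. The gap between the two cases is at least $D/(6m)=\Omega(k^{1/(4m^3)})$. Also $\log N\le k$ for large $n$, by (5), so $(\log N)^\varepsilon\le k^\varepsilon$.

**Proof of (a).** Let $A$ be the following signed biadjacency matrix. The edge between $\omega$ and $(\lambda,j)$ receives the entry $\chi(\xi-j)$, where $\xi$ is the first standard coordinate of the point. Since every $v_i$ has first coordinate 1, $\xi$ takes each value exactly once on each line. Put $k=\lceil M/36\rceil$.

If $\Phi$ is unsatisfiable, (13) bounds the squared Frobenius norm of every $k\times k$ submatrix. AM–GM gives
$$\Gamma_k(A)^2\le108\,mp/D.$$

If $\Phi$ is satisfiable, let $B$ be the $M\times L$ submatrix given by a consistent labelling, and put $G=B^{\mathsf T}B$. By (12), the diagonal entries of $G$ are $p-1$, and distinct copies of the same line give the entry $-1$. Two different lines meet in at most one point. They give an entry in $\{0,\pm1\}$, which is zero if they do not meet.

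Each row of $G$ thus has at most $t-1+p(D-1)t\le p^2$ nonzero off-diagonal entries. Consequently,
$$\operatorname{tr}G=L(p-1),\qquad\operatorname{tr}G^2\le2p^2L.$$
The eigenvalues that are at least $(p-1)/2$ have sum at least $L(p-1)/2$. By Cauchy–Schwarz, their number is at least
$$\frac{L(p-1)^2}{8p^2}\ge\frac M{36},$$
and hence at least $k$.

By Cauchy–Binet, the squared $k\times k$ minors of $B$ sum to at least $((p-1)/2)^k$. There are at most $4^M\le4^{36k}$ of them, so
$$\Gamma_k(A)^2\ge4^{-36}(p-1)/2.$$
The gap in $\Gamma_k$ is therefore $\Omega(\sqrt D)=\Omega(k^{1/(8m^3)})$.

With $\varepsilon=1/(9m^3)$, an algorithm as in (a) or (b) would decide $\Phi$ in time $2^{O(n^\delta)}$, a contradiction. ∎

## 7. What remains open

A polylogarithmic gap remains between Theorems 1 and 2. The lower bounds use assumptions stronger than $\mathrm P\ne\mathrm{NP}$. They also concern a prescribed $k$, so they do not decide whether the determinant lower bound $\max_k\Gamma_k(A)$ can be approximated within a constant.
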